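\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Reg}{\mathrm{R}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dip}{dip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{The Minimax Regret of Bandit Submodular Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In bandit submodular minimization, a learner repeatedly selects a subset of an $n$-element set, an opponent selects a submodular function with values in $[0,1]$, and the learner pays and observes the value of its subset. We determine the minimax pseudo-regret of this game against an adaptive opponent, for all $n$ and all horizons $T$, up to logarithmic factors. It is
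\[
 \wt\Theta\big(\min\{T,\ (nT)^{2/3},\ n^{7/6}\sqrt T\}\big).
\]
The upper bound also applies to oblivious opponents and to noisy evaluations of a fixed function. In particular, a submodular function can be minimized to expected accuracy $\epsilon$ with $\wt O(n^{7/3}/\epsilon^2)$ noisy evaluations.
\end{abstract}

\section{Introduction}

Submodular functions are the set functions with diminishing marginal costs. Cuts, coverage functions and entropies are examples. In the online version of submodular minimization, the function changes from round to round and the learner competes with a fixed set. The learner has \emph{bandit feedback} if it sees only the value of the set it chose.

With $2^n$ actions and one observed number per round, the learner must use submodularity to draw conclusions about sets it has never played. The difficulty is that the sets which are informative need not be the sets which are cheap. This paper determines the price of this conflict as a function of $n$ and of the number of rounds $T$.

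\subsection{Previous Results}

Hazan and Kale~\cite{HK} introduced the problem. They showed that the regret is of order $\sqrt{nT}$ under full information, gave an $O(nT^{2/3})$ bound under bandit feedback, and left the optimal bandit rate open.

Bounds of order $\sqrt T$ follow by applying bandit convex optimization to the Lov\'asz extension~\cite{BE,BLE}; see~\cite{Lbook} for an account. Lattimore's bound~\cite{L20} gives $\wt O(n^{5/2}\sqrt T)$ in this way. For a fixed function observed with noise, Fokkema et al.~\cite{FHLM} obtained $\wt O(n^{3/2}\sqrt T)$. Ito~\cite{Ito} studied the easier task of returning one good set after $T$ noisy evaluations, and proved that the optimal error lies between $\Omega(n/\sqrt T)$ and $O(n^{3/2}/\sqrt T)$.

We know of no published $\sqrt T$ bound for submodular functions whose exponent of $n$ is below $3/2$, and of no lower bound beyond the rate $n\sqrt T$ of linear bandits~\cite{DHK}. Superlinear lower bounds based on hidden curvature have been given for general convex losses~\cite{Raj}, but those losses are not Lov\'asz extensions.

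\subsection{Our Results}

We show that the game has three regimes, separated by the horizons $T=n^2$ and $T=n^3$. In the last regime the exponent of $n$ is $7/6$.

Our proofs have parallels in the analysis of two-outcome partial-monitoring games by Antos, Bart\'ok, P\'al and Szepesv\'ari~\cite{ABPS}. They cut an ordered chain of actions into subgames that share their end actions, learn inside the subgames, and show that crossing the boundaries costs only logarithmic factors. Their lower bound charges all information to plays of costly actions. We apply the idea of learning locally and crossing boundaries cheaply to the chain of level sets of the learner's current estimate. For the upper bound, we cut this chain into subgames on at most $n^{2/3}$ elements each, and we control changes of the order by a potential with logarithmic range per element. For the lower bound, we make every informative set costly, while hiding a set that is exempt from the cost.

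Several other ingredients are borrowed. The information-theoretic method is due to Russo and Van Roy~\cite{RV}, its minimax use to Bubeck et al.~\cite{BDKP}, and its extension to general potentials to Lattimore and Szepesv\'ari~\cite{LS}. Paying for smoothing with curvature comes from~\cite{BLE}, and Gaussian estimates like Lemma~\ref{lem:gauss}(b) from~\cite{LG}. Our covariance equation resembles that of Maronna's robust estimator~\cite{Mar}. Hiding a set behind concentration of measure is a standard device in query lower bounds~\cite{FMV,SF,CCK}.

\section{Basic Definitions and Notations}

Let $[n]=\{1,\dots,n\}$. A function $f:2^{[n]}\to\R$ is \emph{submodular} if $f(S\cup S')+f(S\cap S')\le f(S)+f(S')$ for all $S,S'$.

In round $t=1,\dots,T$, the opponent chooses a submodular $f_t:2^{[n]}\to[0,1]$ as a function of the learner's earlier sets. The learner chooses $S_t$, possibly at random, and observes $f_t(S_t)$. The \emph{minimax regret} is
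\[
 \Reg(n,T)=\inf_{\text{learner}}\ \sup_{\text{opponent}}\ \max_{A\subseteq[n]}\ \E\sum_{t=1}^T\big(f_t(S_t)-f_t(A)\big).
\]
The maximum is outside the expectation, so this is the usual pseudo-regret. Against an oblivious opponent, pseudo-regret and expected regret coincide.

We write $|z|$ for the Euclidean norm, $\|z\|_M^2=z^\top Mz$, and $\{z>\theta\}=\{i:z_i>\theta\}$. Let $g:2^B\to\R$ and $z\in\R^B$, and list $B$ as $i_1,\dots,i_d$ in decreasing order of $z$. The \emph{Lov\'asz extension} is
\[
 \hat g(z)=\sum_{k=1}^d z_{i_k}\big(g(\{i_1,\dots,i_k\})-g(\{i_1,\dots,i_{k-1}\})\big).
\]
It is linear in $g$ and positively homogeneous in $z$. It satisfies $\hat g(\one_S)=g(S)-g(\emptyset)$ and $\hat g(z+a\one)=\hat g(z)+a(g(B)-g(\emptyset))$, and
\begin{equation}\label{eq:layer}
 \int_a^b g(\{z>\theta\})\,d\theta=\hat g(z)-a\,g(B)+b\,g(\emptyset)\qquad\text{for }z\in[a,b]^B.
\end{equation}
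If $g$ is submodular with values in $[0,1]$, then $\hat g$ is convex~\cite{Lov} and $\sqrt d$-Lipschitz.

The symbols $\wt O$, $\wt\Omega$ and $\wt\Theta$ hide absolute constants and fixed powers of $\ln(2nT)$. Throughout,
\[
 K=C_0\sqrt{\ln(2nT)},\qquad \ell=1+2K,\qquad \varepsilon=(2nT)^{-10},
\]
where $C_0$ is a large absolute constant. We write $\negl$ for a term of size $O((nT)^{-3})$. By the choice of $C_0$, this covers the Gaussian tail terms of the form $\mathrm{poly}(nT)\,e^{-\Omega(K^2)}$ that occur below.

\section{Characterization of the Minimax Regret}

\begin{theorem}[Minimax regret]\label{thm:main}
For all $n,T\ge1$,
\[
 \Reg(n,T)=\begin{cases}
 \wt\Theta(T), & T\le n^2;\\
 \wt\Theta\big((nT)^{2/3}\big), & n^2\le T\le n^3;\\
 \wt\Theta\big(n^{7/6}\sqrt T\big), & T\ge n^3.
 \end{cases}
\]
\end{theorem}

We call these horizons \emph{short}, \emph{intermediate} and \emph{long}. The upper bound for short horizons is trivial. For intermediate horizons it follows from a standard smoothing argument, given in the Appendix. Section~\ref{sec:upper} proves the upper bound for long horizons, and Section~\ref{sec:lower} proves all three lower bounds.

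\begin{corollary}[Noisy minimization]
Suppose that evaluations of a submodular $f:2^{[n]}\to[0,1]$ return independent, unbiased values in $[0,1]$. With $T$ evaluations one can find a set $S$ with $\E f(S)-\min f=\wt O(n^{7/6}/\sqrt T)$.
\end{corollary}

\begin{proof}
The learner of Section~\ref{sec:upper} uses only a random bit with mean $f_t(S_t)$, and such a bit can be generated from a noisy evaluation. Run this learner with $f_t=f$ and return one of its $T$ sets uniformly at random.
\end{proof}

\section{Examples}

The following examples illustrate the obstacles that the proofs address.

\begin{example}[A Wall]
Let $n=2$ and $1>x_1>x_2>0$. For a uniform $\theta\in[0,1]$, the set $\{x>\theta\}$ equals $\emptyset$, $\{1\}$ or $\{1,2\}$. The values of $f$ on this chain determine $\nabla\hat f(x)$. However, the middle set is played only with probability $x_1-x_2$. Information is therefore scarce near the \emph{wall} $x_1=x_2$, where the chain changes.
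\end{example}

\begin{example}[Paying for Information]
Let $A$ be an unknown set of size $n/2$, and let
\[
 f(S)=\tfrac12+\kappa\,|S|(n-|S|)/n-\delta\big(|S\cap A|-|S\setminus A|\big).
\]
The sets $\emptyset$ and $[n]$ carry no penalty and say nothing about $A$. One might try to make the game hard by increasing $\kappa$. This fails because $A$ pays the penalty too: for $\kappa\ge2\delta$, the empty set is optimal.
\end{example}

\begin{example}[A Hidden Dip]
Lemma~\ref{lem:dip} below removes almost all of this penalty at $A$, without changing $f$ on sets that are nearly uncorrelated with $A$. This permits $\kappa\approx\delta\sqrt n$. The dip stays hidden only while the learner considers all elements about equally likely to lie in $A$. Our opponent therefore keeps regrouping the elements according to their posterior probabilities.
\end{example}

\section{Upper Bound for Long Horizons}\label{sec:upper}

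\subsection{The strategy}

The learner replaces $f_t(S_t)$ by a random bit $o_t$ with that mean and uses only these bits. It then has finitely many deterministic strategies. By the minimax theorem for a game in which one player has finitely many strategies, it suffices to bound the Bayesian regret for every finitely supported prior on pairs (opponent, $A$). Fix such a prior and set
\[
 w=\lceil n^{2/3}\rceil,\qquad L=\lceil n/w\rceil,\qquad \eta=n^{-1/6}T^{-1/2},\qquad \gamma=32K\ell\eta n .
\]
We may assume $\gamma L\le1/8$, since otherwise $T=\wt O(n^{7/6}\sqrt T)$.

We describe one round, conditioning on the past and dropping the index $t$. Let
\[
 x=\E\one_A,\qquad \bar f=\E f,\qquad f_A=\E[f\mid A],\qquad \Delta(S)=\bar f(S)-\min\bar f,\qquad
 \bar\Delta=\int_0^1\Delta(\{x>\theta\})\,d\theta .
\]
Both $\bar f$ and $f_A$ are submodular. The first step is to cut the chain of level sets of $x$ at sets that are cheap to play.

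\begin{lemma}[Cutting the chain]\label{lem:cut}
The elements, sorted by decreasing $x_i$, can be split into $m=\wt O(L)$ consecutive, possibly empty blocks $B_1,\dots,B_m$ of size at most $w$, so that the following holds with $C_j=B_1\cup\dots\cup B_j$. There are numbers $1=\alpha_0\ge\dots\ge\alpha_m=0$ and $\rho_j\in[\gamma,1]$ such that
\begin{itemize}
\item[(a)] $x_i\in[\alpha_j,\alpha_{j-1}]$ for $i\in B_j$, and $\alpha_{j-1}-\alpha_j\le\rho_j$;
\item[(b)] $\sum_j\rho_j\le3$;
\item[(c)] $\sum_j\rho_j\big(\Delta(C_{j-1})+\Delta(C_j)\big)\le6\bar\Delta+16\gamma L$.
\end{itemize}
\end{lemma}
The proof is in the Appendix.

The $j$-th subgame consists of the sets between $C_{j-1}$ and $C_j$, so consecutive subgames share one action. Within a subgame we play a level set of a Gaussian perturbation of $x$. The next lemma supplies its covariance.

\begin{lemma}[One subgame]\label{lem:local}
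Let $1\le|B|=d\le n$, $y\in[0,1]^B$ and $0<\rho\le1$. Let $(g,u)$ be a finitely supported random pair, where $g:2^B\to[0,1]$ is submodular, $u\in\R^B$, $\E u=0$ and $|u|\le\sqrt d$. Put
\[
 G(z)=\hat g(y+z)+Kg(B)+(1+K)g(\emptyset),\qquad F=\E G,\qquad h=g-\E g .
\]
There is a matrix $0\prec\Sigma\preceq I$ with the following property. Draw $Y\sim\mathcal N(0,\Sigma)$ and a uniform $\theta\in[-K,1+K]$, independently of each other and of $(g,u)$, and let $S=\{y+Y>\theta\}$. Then
\[
 \rho\,\E\big[F(Y)-G(u/\rho)\big]\le-\ell\,\E\big[h(S)\ip{Y,u}\big]
 +\wt O\Big(\sqrt{(d^{3/2}+\rho d^2)\,\rho\,\E h(S)^2}\Big)+\negl .
\]
\end{lemma}
The proof is in Section~\ref{sec:local}. By~\eqref{eq:layer}, the constant in the definition of $G$ gives
\begin{equation}\label{eq:G}
 G(z)=\int_{-K}^{1+K}g(\{y+z>\theta\})\,d\theta\qquad\text{whenever }\|z\|_\infty\le K.
\end{equation}

For each nonempty block $B_j$, let $\bar u_j$ be the average of the coordinates of $\one_A-x$ in $B_j$. Apply the lemma with
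\[
 \rho=\rho_j,\qquad y=\frac{x_{B_j}-\alpha_j\one}{\rho_j},\qquad g=f_A(C_{j-1}\cup\cdot\,),\qquad u=(\one_A-x)_{B_j}-\bar u_j\one .
\]
We give the resulting objects the index $j$. Let $\nu_j$ be the law of $C_{j-1}\cup S$, and put $\nu_j=0$ for empty blocks. The learner draws its set from the distribution $\pi$ that consists of
\[
 \frac1{16}\sum_{j=1}^m\rho_j\big(\nu_j+\delta_{C_{j-1}}+\delta_{C_j}\big)
\]
and has its remaining mass on a minimizer of $\bar f$. Here $\delta_C$ is a point mass. The displayed measure has total mass at most $9/16$.

\subsection{Proof of the upper bound}

\begin{theorem}\label{thm:upper}
For all $n,T\ge1$, we have $\Reg(n,T)=\wt O(n^{7/6}\sqrt T)$.
\end{theorem}

Add a dummy element $0$ that always belongs to $A$, and a dummy element $n+1$ that never does. Thus $x_0=1$ and $x_{n+1}=0$. Define the potential
\[
 \Psi=-\Ent(A)+\frac1n\sum_{0\le i<k\le n+1}\phi(x_i-x_k),\qquad
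 \phi(z)=(|z|+\gamma)\ln(1+|z|/\gamma)-|z| ,
\]
where $\Ent(A)$ is the entropy of the posterior of $A$. We have $\phi''(z)=1/(|z|+\gamma)$, so movements of $x$ count more near a wall. On the other hand, $0\le\phi\le\ln(1+1/\gamma)$ on $[-1,1]$, so $\Psi$ ranges over an interval of length $\wt O(n)$.

Suppose that $S$ is played. Let $o$ be the observed bit and $x'=\E[\one_A\mid o]$. Let $\mathcal I(S)$ be the mutual information of $A$ and $o$, and put
\[
 W_{ik}(S)=\E\phi(x_i'-x_k')-\phi(x_i-x_k)\ge0,\qquad c(S)=\Cov(f(S),\one_A).
\]
The expected increase of $\Psi$ is then $\Gamma(S)=\mathcal I(S)+\frac1n\sum_{i<k}W_{ik}(S)$.

\begin{lemma}\label{lem:wall}
We have $\mathcal I(S)\ge2\E(f_A(S)-\bar f(S))^2$. If $\rho\ge\max\{\gamma,|x_i-x_k|\}$ and $0<\lambda\le1$, then
\[
 |c_i(S)-c_k(S)|\le W_{ik}(S)/\lambda+2\rho\lambda .
\]
\end{lemma}

\begin{proof}
The first claim is Pinsker's inequality. For the second, put $z=x_i-x_k$ and $z'=x_i'-x_k'$. Since $\phi''(z+t)\ge1/(2\rho+|t|)$,
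\[
 \phi(z')-\phi(z)-\phi'(z)(z'-z)\ge\int_0^{|z'-z|}\ln\Big(1+\frac t{2\rho}\Big)dt
 \ge\lambda|z'-z|-2\rho(e^\lambda-1-\lambda).
\]
Take expectations, using $\E z'=z$ and $e^\lambda-1-\lambda\le\lambda^2$. Finally, $c_i(S)-c_k(S)=\E[o\,(z'-z)]$ has absolute value at most $\E|z'-z|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We show that in every round
\begin{equation}\label{eq:round}
 \E_\pi\bar f-\E f(A)\le\frac1\eta\E_\pi\Gamma+\wt O(\eta n^{4/3}).
\end{equation}
The expected increases of $\Psi$ telescope. Hence~\eqref{eq:round} bounds the Bayesian regret by $\wt O(n/\eta+\eta n^{4/3}T)=\wt O(n^{7/6}\sqrt T)$. Below we omit $O(n)$ negligible terms, which the last term of~\eqref{eq:round} absorbs. Sums involving subgames run over the nonempty blocks.

\emph{The cost of exploration.} Let $\sigma_j=\rho_j(\E F_j(Y_j)-F_j(0))$, which is nonnegative by convexity. By~\eqref{eq:G}, we have $\ell\,\E_{\nu_j}\bar f=\E F_j(Y_j)+\negl$. Now consider~\eqref{eq:G} at $z=0$. If $\alpha_j<\alpha_j+\rho_j\theta<\alpha_{j-1}$, then $C_{j-1}\cup\{y>\theta\}=\{x>\alpha_j+\rho_j\theta\}$. For almost every other $\theta$, this set is $C_{j-1}$ or $C_j$. Therefore
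\[
 \rho_j\E_{\nu_j}\Delta\le\sigma_j+\int_{\alpha_j}^{\alpha_{j-1}}\Delta(\{x>\theta\})\,d\theta+\rho_j\big(\Delta(C_{j-1})+\Delta(C_j)\big).
\]
Lemma~\ref{lem:cut}(c) gives $16\,\E_\pi\Delta\le\sum_j\sigma_j+13\bar\Delta+32\gamma L$, and so
\begin{equation}\label{eq:cost}
 \E_\pi\bar f\le\int_0^1\bar f(\{x>\theta\})\,d\theta+\sum_j\sigma_j+2\gamma L .
\end{equation}

\emph{Splitting the regret.} The blocks follow the order of $x$, so
\[
 \int_0^1f_A(\{x>\theta\})\,d\theta=f_A(\emptyset)+\sum_j\hat g_j(x_{B_j}).
\]
By submodularity, $f_A(A\cap C_j)-f_A(A\cap C_{j-1})\ge\hat g_j(\one_{A\cap B_j})$. Summing gives $f_A(A)\ge f_A(\emptyset)+\sum_j\hat g_j(\one_{A\cap B_j})$. Homogeneity and the translation rule give
\[
 \hat g_j(x_{B_j})-\hat g_j(\one_{A\cap B_j})=\rho_j\big(G_j(0)-G_j(u_j/\rho_j)\big)-\bar u_j\big(f_A(C_j)-f_A(C_{j-1})\big).
\]
Taking expectations and using~\eqref{eq:cost}, we obtain
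\begin{equation}\label{eq:split}
 \E_\pi\bar f-\E f(A)\le\sum_j\rho_j\E\big[F_j(Y_j)-G_j(u_j/\rho_j)\big]
 -\sum_j\E\big[\bar u_j(f(C_j)-f(C_{j-1}))\big]+2\gamma L .
\end{equation}

\emph{Terms inside a subgame.} Fix a block of size $d$ and apply Lemma~\ref{lem:local}. By the arithmetic--geometric mean inequality and Lemma~\ref{lem:wall}, its square-root term is at most
\[
 \frac{\rho_j}{16\eta}\E_{\nu_j}\mathcal I+\wt O\big(\eta(d^{3/2}+\rho_jd^2)\big).
\]
For fixed $Y$ and $S$, write $c=c(C_{j-1}\cup S)$. Averaging over $A$ gives
\[
 \E\big[h_j(S)\ip{Y,u_j}\big]=\frac1d\sum_{i<k,\ i,k\in B_j}(Y_i-Y_k)(c_i-c_k).
\]
Up to a negligible error we may assume $\|Y\|_\infty\le K$. Apply Lemma~\ref{lem:wall} with $\lambda=\gamma/(\rho_jd)\le1$. The first term in Lemma~\ref{lem:local} is then at most
\[
 \frac{2K\ell}d\sum_{i<k,\ i,k\in B_j}\E_{\nu_j}|c_i-c_k|
 \le\frac{\rho_j}{16\eta n}\sum_{i<k}\E_{\nu_j}W_{ik}+64K^2\ell^2\eta n .
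\]
Consequently, the first sum in~\eqref{eq:split} is at most
\begin{equation}\label{eq:inside}
 \frac1{16\eta}\sum_j\rho_j\E_{\nu_j}\Gamma+\wt O\big(\eta(n\sqrt w+w^2+nL)\big).
\end{equation}

\emph{Terms at the shared actions.} Group the second sum in~\eqref{eq:split} by the distinct sets $C$ among $C_0,\dots,C_m$. Let $B$ be the last nonempty block inside $C$, and let $B'$ be the first nonempty block outside $C$. Use $B=\{0\}$ if $C=\emptyset$, and $B'=\{n+1\}$ if $C=[n]$.

The contribution of $C$ is the difference between the averages of $c(C)$ over $B'$ and over $B$. It is therefore at most $|c_i(C)-c_k(C)|$ for some $i\in B$ and $k\in B'$. Let $\rho(C)$ be the sum of the $\rho_j$ with $C\in\{C_{j-1},C_j\}$. Lemma~\ref{lem:cut}(a) gives $|x_i-x_k|\le\rho(C)$. Lemma~\ref{lem:wall} with $\lambda=16\eta n/\rho(C)\le1$ now bounds the contribution by
\[
 \frac{\rho(C)}{16\eta}\Gamma(C)+32\eta n .
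\]
Add these at most $m+1$ bounds to~\eqref{eq:inside}. The terms containing $\Gamma$ sum to at most $\E_\pi\Gamma/\eta$. Since $n\sqrt w$, $w^2$ and $nL$ are all $O(n^{4/3})$, this proves~\eqref{eq:round}.
\end{proof}

\subsection{Analysis of one subgame}\label{sec:local}

Let $Y\sim\mathcal N(0,\Sigma)$ with $\frac\varepsilon2I\preceq\Sigma\preceq I$. Write $\|z\|_*=\|z\|_{\Sigma^{-1}}$, and $\wt H(z)=\E H(z+Y)$ for a function $H$. With $\theta$ and $S$ as in Lemma~\ref{lem:local}, let $P_z$ be the law of $(\theta,\{y+z+Y>\theta\})$. Put
\[
 \omega=\E[\Sigma^{-1}Y\mid\theta,S],\qquad J=\E\,\omega\omega^\top\preceq\Sigma^{-1}.
\]
Thus $J$ is the Fisher information of the family $P_z$ at $z=0$.

\begin{lemma}[Gaussian estimates]\label{lem:gauss}
Let $\|z\|_*\le1/K$.
\begin{itemize}
\item[(a)] If $\E H(Y)^2\le b^2$, then $\wt H(z)$ and its first and second derivatives at $z$, in directions of unit $\|\cdot\|_*$-norm, are $O(b)$.
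\item[(b)] Let $F$ be convex and $\sqrt d$-Lipschitz, and let $N=\nabla^2\wt F(0)$. Then $0\preceq N\preceq\sqrt{2d/\varepsilon}\,I$. For $|p|,|p'|\le\sqrt d$,
\[
 |p^\top(\nabla^2\wt F(z)-N)p'|\le3K\|z\|_*\|p\|_N\|p'\|_N+\mathrm{poly}(nT)\,e^{-K^2/2}.
\]
\item[(c)] $\chi^2(P_z\,\|\,P_0)\le5\|z\|_J^2+O(e^{-K^2/4})$.
\item[(d)] If $0\preceq\Sigma'\preceq\Sigma$, then $\tr(J\Sigma')=O(\sqrt{d\tr\Sigma'})$.
\end{itemize}
\end{lemma}
The proof is in the Appendix. Part (d) uses that the learner plays a level set: a small perturbation affects only the few elements close to the threshold.

\begin{proof}[Proof of Lemma~\ref{lem:local}]
\emph{Step 1: the covariance.} For a matrix $V\succeq\varepsilon I$, define
\[
 \Sigma=V(I+V)^{-1},\quad u'=u-\Sigma u=(I+V)^{-1}u,\quad q=\|u'\|_*,\quad D=\sqrt d+q,\quad r=\frac qD,\quad s=\frac1{60KD}.
\]
Then $\frac\varepsilon2I\preceq\Sigma\preceq I$. Also $|u'|\le\sqrt d$, $\|\Sigma u\|_*\le\sqrt d$ and $\|u\|_*\le D$.

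Brouwer's theorem, applied on $\{\varepsilon I\preceq V\preceq(\varepsilon+d/\rho)I\}$, gives a solution of
\[
 V=\varepsilon I+\frac1{8\rho}\E[s\,uu^\top].
\]
Fix this solution. It satisfies
\begin{equation}\label{eq:moments}
 \E[s\,u'u^\top]=8\rho\big(\Sigma-\varepsilon(I+V)^{-1}\big),\qquad \E[s\,u'u'^\top]\preceq8\rho\Sigma .
\end{equation}
In particular, $\E[sq^2]\le8\rho d$. Since $r^2\le60Ksq^2/\sqrt d$,
\begin{equation}\label{eq:r}
 d\,\E r^2\le480K\rho d^{3/2}.
\end{equation}

We claim that also
\begin{equation}\label{eq:J}
 \E\|u'\|_J^2=\wt O(\rho d^{3/2}).
\end{equation}
On the event $q\le\sqrt d$ we have $\|u'\|_J^2\le q^2\le4r^2d$, so~\eqref{eq:r} applies. Since $q\le\sqrt{2d/\varepsilon}$, the remaining outcomes are covered by $O(\ln(1/\varepsilon))$ events $\mathcal E=\{Q<q\le2Q\}$ with $Q\ge\sqrt d$.

For such an event, put $M=\E[u'u'^\top\one_{\mathcal E}]$. On $\mathcal E$ we have $s\ge1/(180KQ)$, so~\eqref{eq:moments} gives $M\preceq\lambda\Sigma$ with $\lambda=1440KQ\rho$. Hence
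\[
 Q^2\Pr(\mathcal E)\le\tr(\Sigma^{-1}M)\le\lambda d,\qquad \tr(M/\lambda)\le d\Pr(\mathcal E)/\lambda\le d^2/Q^2 .
\]
Lemma~\ref{lem:gauss}(d) with $\Sigma'=M/\lambda$ yields $\tr(JM)=O(\lambda d^{3/2}/Q)=O(K\rho d^{3/2})$. This proves~\eqref{eq:J}.

\emph{Step 2: a supporting plane.} Let $t$ be an independent uniform variable on $[0,1]$, and put
\[
 v=v_t=s(tu'+ru),\qquad\text{so that}\qquad\|v\|_*\le2sq=\frac r{30K}.
\]
Average the subgradient inequality for $G$ at $v+Y$ over $Y$. Gaussian integration by parts gives
\begin{equation}\label{eq:plane}
 \rho\,G(u/\rho)\ge\mathcal L(G):=\rho\Big(\wt G(v)-\ip{\nabla\wt G(v),v}-\tr\big(\Sigma\nabla^2\wt G(v)\big)\Big)+\ip{\nabla\wt G(v),u}.
\end{equation}
The functional $\mathcal L$ is linear. We bound $\mathcal L(F)$ and $\mathcal L(H)$ separately, where $H=G-F$.

\emph{Step 3: curvature pays for the smoothing.} Let $N=\nabla^2\wt F(0)$, $a=\|u'\|_N$ and $b=\|u\|_N$. Then $\|v\|_N\le s(a+rb)$. On the segment from $0$ to $v$, the factor $3K\|z\|_*$ in Lemma~\ref{lem:gauss}(b) is at most $r/10$. Integrating along this segment gives, up to negligible terms,
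\begin{align*}
 \wt F(v)-\ip{\nabla\wt F(v),v}-\tr\big(\Sigma\nabla^2\wt F(v)\big)&\ge\wt F(0)-\|v\|_N^2-2\tr(N\Sigma),\\
 \ip{\nabla\wt F(v)-\nabla\wt F(0),u}&\ge st\,u'^\top Nu+srb^2-\tfrac1{10}sr(a+rb)b .
\end{align*}
Since $s\le1/60$ and $r,\rho\le1$,
\[
 \rho\|v\|_N^2+\tfrac1{10}sr(a+rb)b\le\tfrac s{10}(a^2+rb^2)+\tfrac s{20}(a^2+3rb^2)\le\tfrac14sa^2+srb^2 .
\]
It follows that
\[
 \mathcal L(F)\ge\rho\wt F(0)+\ip{\nabla\wt F(0),u}+st\,u'^\top Nu-\tfrac14sa^2-2\rho\tr(N\Sigma)-\negl .
\]
Now $\E u=0$, and $\varepsilon\tr N$ is negligible. By~\eqref{eq:moments},
\[
 \E[st\,u'^\top Nu]\ge4\rho\tr(N\Sigma)-\negl,\qquad \E[sa^2]\le8\rho\tr(N\Sigma).
\]
Therefore
\begin{equation}\label{eq:LF}
 \E\mathcal L(F)\ge\rho\,\E F(Y)-\negl .
\end{equation}

\emph{Step 4: the estimation error.} Fix $(g,u)$, and let $\beta^2$ be the mean of $h(S)^2$ over $S$. Identity~\eqref{eq:G} also holds for the pair $(H,h)$. In this step we omit Gaussian tail terms. They remain negligible after division by $s$, because $1/s\le\mathrm{poly}(nT)$.

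By~\eqref{eq:G} and Jensen's inequality, $\E H(Y)^2\le\ell^2\beta^2$. Lemma~\ref{lem:gauss}(a) shows that the first term of $\mathcal L(H)$ is $O(\ell\beta\rho d)$.

In the second term, write $u=\Sigma u+u'$. By Lemma~\ref{lem:gauss}(a) again,
\[
 \ip{\nabla\wt H(v),\Sigma u}=\ip{\nabla\wt H(0),\Sigma u}+O(\ell\beta r\sqrt d)
 =\ell\,\E\big[h(S)\ip{Y,u}\big]+O(\ell\beta r\sqrt d).
\]
For the part containing $u'$, averaging over $t$ gives
\[
 \int_0^1\ip{\nabla\wt H(v_t),u'}\,dt=\frac{\wt H(v_1)-\wt H(v_0)}s .
\]
By~\eqref{eq:G}, $\wt H(v_t)=\ell\,\E_{P_{v_t}}h$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:gauss}(c) give $|\wt H(v_t)-\wt H(0)|=O(\ell\beta\|v_t\|_J)$. Moreover, $\|v_t\|_J\le s(2\|u'\|_J+r\sqrt d)$. Altogether,
\[
 \int_0^1\mathcal L(H)\,dt\ge\ell\,\E\big[h(S)\ip{Y,u}\big]-O\Big(\ell\beta\big(\rho d+r\sqrt d+\|u'\|_J\big)\Big)-\negl .
\]
Average over $(g,u)$ and apply the Cauchy--Schwarz inequality with~\eqref{eq:r} and~\eqref{eq:J}. Adding~\eqref{eq:LF} and using~\eqref{eq:plane} proves the lemma.
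\end{proof}

\section{Lower Bound for All Horizons}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For all $n,T\ge1$, we have $\Reg(n,T)=\wt\Omega\big(\min\{T,(nT)^{2/3},n^{7/6}\sqrt T\}\big)$.
\end{theorem}

We first construct the hidden dip on one block.

\begin{lemma}[Hidden dip]\label{lem:dip}
Let $A\subseteq B\ne\emptyset$ and $\tau\ge0$. For $S\subseteq B$, put
\[
 p(S)=\frac{|S||B\setminus S|}{|B|},\qquad D(S)=|S\cap A|-\frac{|S||A|}{|B|},\qquad \dip(S)=\frac{(D(S)-\tau)_+^2}{p(A)},
\]
with $\dip=0$ if $p(A)=0$. Then $p-\dip$ is submodular, both $p$ and $\dip$ take values in $[0,|B|/4]$, and $p(A)-\dip(A)\le2\tau$.
\end{lemma}

\begin{proof}
The second difference of $p$ in two distinct elements is $-2/|B|$. This settles the case $p(A)=0$, so assume that $a=|A|/|B|$ lies in $(0,1)$.

Adding an element changes $D$ by $1-a$ if the element is in $A$, and by $-a$ otherwise. The function $z\mapsto(z-\tau)_+^2/p(A)$ has second derivative in $[0,2/p(A)]$. Hence the second difference of $-\dip$ is nonpositive if the two elements are on the same side of $A$. Otherwise it is at most $2a(1-a)/p(A)=2/|B|$. All second differences of $p-\dip$ are thus nonpositive, which is submodularity. The other claims follow from $D(S)\le D(A)=p(A)\le|B|/4$.
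\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Functions that depend only on whether $1\in S$ form a two-armed bandit. The $\Omega(\sqrt T)$ bound for that problem~\cite{ACFS} covers $n<20$. Let $n\ge20$, and in this section set
\[
 L=\lceil n^{1/3}\rceil,\qquad\sigma=\frac1{8K},\qquad
 \delta=\min\Big\{\frac\sigma n,\ \Big(\frac{\sigma^2}{10nT}\Big)^{1/3},\ \frac{\sigma n^{1/6}}{\sqrt{640KT}}\Big\},\qquad
 \kappa=\frac{10\delta^3T}{\sigma^2}.
\]
These choices give
\begin{equation}\label{eq:params}
 L\le n/5,\qquad \delta^2n/\sigma^2\le1/20,\qquad \kappa\le1/n,\qquad 8\kappa Kn^{2/3}\le\delta n/8 .
\end{equation}
Fix a learner. Draw $\xi\sim\mathcal N(0,I_n)$ and independent $\zeta_1,\dots,\zeta_T\sim\mathcal N(0,\sigma^2)$, and let $A=\{\xi>0\}$.

\emph{An ideal game.} We define a game without dips, in which the posterior of $\xi$ before round $t$ is $\mathcal N(\mu_t,\Sigma_t)$ with $\Sigma_t=(I+Q_t)^{-1}$. Initially $\mu_1=0$ and $Q_1=0$.

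Divide $[0,1]$ into $L$ equal intervals. In round $t$, group the elements into blocks according to the interval that contains their posterior probability of lying in $A$. Let $p_t(S)$ be the sum, over the nonempty blocks $B$, of the penalties $p(S\cap B)$ from Lemma~\ref{lem:dip}. Let $P_t$ be the orthogonal projection onto the space of vectors that
\begin{itemize}
\item sum to zero on every block, and
\item are orthogonal to all eigenvectors of $Q_t$ with eigenvalue above $1/20$.
\end{itemize}
The ideal loss is
\[
 f_t^0(S)=\tfrac12+\zeta_t+\kappa p_t(S)-\delta\ip{P_t\one_S,\xi-\mu_t}.
\]
The learner receives $f_t^0(S_t)$ clipped to $[0,1]$, while the posterior is defined from the unclipped values. Each of these is a linear Gaussian measurement of $\xi$. So the posterior stays Gaussian, with
\[
 Q_{t+1}=Q_t+(\delta/\sigma)^2(P_t\one_{S_t})(P_t\one_{S_t})^\top .
\]
The update has norm at most $1/20$, and it acts within the span of the eigenvectors with eigenvalue at most $1/20$. By induction, $\|Q_t\|\le1/10$. Hence $\frac{10}{11}I\preceq\Sigma_t\preceq I$.

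The penalty $p_t(S)$ is the squared norm of the projection of $\one_S$ onto the vectors with zero block sums. Thus $|P_t\one_S|^2\le p_t(S)$, and information is bounded by the penalty paid:
\begin{equation}\label{eq:info}
 \E\tr Q_t\le(\delta/\sigma)^2Z,\qquad\text{where }Z=\E\sum_{s=1}^Tp_s(S_s).
\end{equation}

\emph{The advantage of $A$.} Let $\varphi_{t,i}$ be the posterior density of $\xi_i$ at zero. Then $\varphi_{t,i}\le1/2$. Posterior densities average to the prior density, so $\E\varphi_{t,i}=1/\sqrt{2\pi}$. Gaussian integration by parts and $\|\Sigma_t-I\|\le1/10$ give
\[
 \E\big[\ip{P_t\one_A,\xi-\mu_t}\mid\text{past}\big]=\sum_i\varphi_{t,i}(P_t\Sigma_t)_{ii}
 \ge\frac9{10}\sum_i\varphi_{t,i}-\frac12(n-\tr P_t).
\]
Since $n-\tr P_t\le L+20\tr Q_t$, it follows from~\eqref{eq:params} and~\eqref{eq:info} that
\begin{equation}\label{eq:adv}
 \E\ip{P_t\one_A,\xi-\mu_t}\ge n/4-10(\delta/\sigma)^2Z .
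\end{equation}
In contrast, $\E\ip{P_t\one_{S_t},\xi-\mu_t}=0$, because $S_t$ and $\xi$ are independent given the past.

\emph{Adding the dips.} Let $\dip_t(S)$ be the sum over blocks of the values $\dip(S\cap B)$ from Lemma~\ref{lem:dip}, with hidden set $A\cap B$ and
\[
 \tau_B=|B|/L+2K\sqrt{|B|}.
\]
Then $f_t=f_t^0-\kappa\dip_t$ is submodular, and
\begin{equation}\label{eq:exempt}
 p_t(A)-\dip_t(A)\le2\sum_B\tau_B\le2\big(n/L+2K\sqrt{nL}\big)\le8Kn^{2/3}.
\end{equation}

We check that, in the ideal game, the learner is unlikely to touch a dip. Condition on the past and on $S_t$. For a block $B$,
\[
 D(S_t\cap B)=\sum_{i\in B}b_i\one_{\{\xi_i>0\}},\qquad\text{with }|b_i|\le1\text{ and }\sum_{i\in B}b_i=0 .
\]
The posterior probabilities within $B$ differ by at most $1/L$, so this sum has mean at most $|B|/L$.

Write $\xi=\xi'+\xi''$ with independent $\xi'\sim\mathcal N(\mu_t,\Sigma_t-I/2)$ and $\xi''\sim\mathcal N(0,I/2)$. Given $\xi'$, the summands are independent. Their total conditional mean is a $\sqrt{|B|}$-Lipschitz function of $\xi'$. Hoeffding's inequality and Gaussian concentration therefore give
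\[
 \Pr\big(D(S_t\cap B)>\tau_B\big)\le2e^{-K^2/2}.
\]
Let $\mathcal G$ be the event that $\dip_t(S_t)=0$, $|\zeta_t|\le1/8$ and $\|\xi-\mu_t\|_\infty\le K$ for all $t$. It fails with probability $O(nTe^{-K^2/2})$. On $\mathcal G$, for every $S$,
\[
 |f_t(S)-\tfrac12|\le\tfrac18+\kappa n/4+\delta nK\le\tfrac12 .
\]

\emph{The real game.} The opponent computes $f_t$ from $\xi$, the $\zeta$'s and the learner's earlier sets. It plays $f_t$ if this function has range in $[0,1]$, and the constant $1/2$ otherwise. Couple the real and ideal games by using the same randomness. On $\mathcal G$ the learner has the same observations in both, and so it plays the same sets.

The real regret is at most $T$ in absolute value, and the ideal losses have second moments bounded by $\mathrm{poly}(nT)$. By the Cauchy--Schwarz inequality, the complement of $\mathcal G$ contributes an error of at most $\mathrm{err}=\mathrm{poly}(nT)\,e^{-K^2/4}$. By~\eqref{eq:adv} and~\eqref{eq:exempt}, the expected regret against $A$ is at least
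\[
 \kappa Z+\delta T\big(n/4-10(\delta/\sigma)^2Z\big)-8\kappa Kn^{2/3}T-\mathrm{err}\ \ge\ \delta nT/8-\mathrm{err}.
\]
Here the terms containing $Z$ cancel by the choice of $\kappa$, and we used~\eqref{eq:params}. For large $C_0$, the right side is at least $\delta nT/16$, which has the claimed order.

Some fixed value of $(\xi,\zeta_1,\dots,\zeta_T)$ does at least as well as this average. It determines an opponent and a fixed comparison set $A$.
\end{proof}

\section{Discussion}

The exponent $7/6$ comes from the same balance in both proofs. With blocks of $w$ elements, the posterior probabilities in a typical block differ by about $w/n$, while sampling fluctuations have relative size $1/\sqrt w$. The two agree at $w=n^{2/3}$. A hidden dip then raises the price of information by a factor $\sqrt w=n^{1/3}$, and the regret grows by the square root of this factor.

Three questions remain open. First, our lower bound needs an opponent that sees the learner's past sets. For oblivious opponents and for noisy minimization, we prove the upper bound but do not show that $7/6$ is optimal. Second, the long-horizon learner is obtained from the minimax theorem, and we do not know how to implement it in polynomial time. Third, one may move the maximum over $A$ inside the expectation. Against adaptive opponents, our lower bound applies to this larger regret, but our upper bound does not.

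\appendix
\section{Remaining Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Split the sorted elements into $L$ consecutive groups of size at most $w$. Choose $L$ closed intervals with disjoint interiors that cover $[0,1]$ in the same order, so that each contains the values $x_i$ of its group. Intervals of length zero are allowed. A group whose interval has length at most $4\gamma$ becomes one block, with $\rho=4\gamma$.

Consider a longer interval $[a,b]$. Put $H=(b-a)/2$, and choose $k_0\ge1$ with $2^{-k_0}H\in(\gamma,2\gamma]$. The points $a+2^{-k}H$ and $b-2^{-k}H$, for $0\le k\le k_0$, delimit $2k_0$ open inner intervals. Each is longer than $\gamma$, and the lengths of neighbors differ by a factor of at most two. In every inner interval $U$, choose a cut $\theta_U$ with
\[
 |U|\,\Delta(\{x>\theta_U\})\le\int_U\Delta(\{x>\theta\})\,d\theta .
\]
The sets $\{x>\theta_U\}$ split the group into $2k_0+1=\wt O(1)$ blocks. Give the two end blocks $\rho=4\gamma$. Give the block between the cuts in neighboring intervals $U$ and $U'$ the value $\rho=|U|+|U'|\le3\min\{|U|,|U'|\}$.

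Let the $\alpha_j$ be the cuts together with the endpoints of the group intervals. Then (a) holds. Each inner interval enters at most two values of $\rho$, and at most $2L$ other blocks were assigned $\rho=4\gamma$. Hence $\sum_j\rho_j\le2+8\gamma L\le3$. The same count, with the choice of the cuts and $\Delta\le1$, gives (c).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
Let $\Lambda_z(Y)=\exp(z^\top\Sigma^{-1}Y-\|z\|_*^2/2)$ be the likelihood ratio of a shift by $z$.

(a) We have $\wt H(z)=\E[H(Y)\Lambda_z(Y)]$. After a linear change of variables, $\Sigma=I$. The first two derivatives of $\Lambda_z$ in unit directions $p,p'$ are then
\[
 \Lambda_z\ip{Y-z,p}\qquad\text{and}\qquad\Lambda_z\big(\ip{Y-z,p}\ip{Y-z,p'}-\ip{p,p'}\big).
\]
For $|z|\le1$, these and $\Lambda_z$ have second moments bounded by an absolute constant. Apply the Cauchy--Schwarz inequality.

(b) At every point $z'$, integration by parts gives
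\[
 p^\top\nabla^2\wt F(z')p'=\E\big[\ip{\nabla F(z'+Y),p}\ip{\Sigma^{-1}Y,p'}\big].
\]
Hence $\|\nabla^2\wt F(z')\|\le\sqrt{2d/\varepsilon}$ everywhere.

Let $t=\|z\|_*>0$ and $X=z^\top\Sigma^{-1}Y/t$. If $|X|\le K$, then $|\Lambda_z-1|\le3Kt$. If $|X|>K$, then $|\Lambda_z-1|\le e^{|X|/K}\le e^{1+K(|X|-K)}$. In both cases,
\[
 |\Lambda_z-1|\le3Kt+3e^{-K^2/2}\big(\Lambda_{Kz/t}+\Lambda_{-Kz/t}\big).
\]
The distributional Hessian of $F$ is a positive semidefinite matrix-valued measure. Multiply it by the density of $Y$ and call the result $\mu$, so that $\nabla^2\wt F(z')=\int\Lambda_{z'}\,d\mu$. Integrate the last display against $|p^\top d\mu\,p'|$, and apply the Cauchy--Schwarz inequality to each of the three terms. The first gives $3Kt\|p\|_N\|p'\|_N$. The other two together give at most $6e^{-K^2/2}\sqrt{2d/\varepsilon}\,|p||p'|$.

(c) For fixed $\theta$ and $S$, the probability $P_z(S\mid\theta)$ is the Gaussian measure of a translated orthant. It is positive, and it is log-concave in $z$ by Pr\'ekopa's theorem. Its logarithmic gradient at zero is $\omega$. Hence $dP_z/dP_0\le e^X$, where now $X=\ip{\omega,z}$.

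The variable $X$ is a conditional expectation of a centered Gaussian with variance at most $K^{-2}$. So $\E X=0$ and $\E e^{\lambda X}\le e^{\lambda^2/(2K^2)}$ for all $\lambda$. Therefore
\[
 \chi^2(P_z\|P_0)\le\E[e^{2X}-1-2X]\le5\E X^2+\E\big[e^{2X}\one_{\{X>1\}}\big]\le5\|z\|_J^2+O(e^{-K^2/4}).
\]

(d) Write $Y=Y'+\Sigma'^{1/2}\xi$ with independent $Y'\sim\mathcal N(0,\Sigma-\Sigma')$ and $\xi\sim\mathcal N(0,I)$. Since $\E[\xi\mid Y]=\Sigma'^{1/2}\Sigma^{-1}Y$, we have $\Sigma'^{1/2}\omega=\E[\xi\mid\theta,S]$.

For any event $\mathcal E$ of positive probability, Jensen's inequality and the Gaussian moment generating function give $|\E[\xi\mid\mathcal E]|^2\le2\ln(1/\Pr(\mathcal E))$. Consequently,
\[
 \tr(J\Sigma')\le\E\big|\E[\xi\mid\theta,Y',S]\big|^2\le2\Ent(S\mid\theta,Y')\le2\sum_i\Ent(\one_{\{i\in S\}}\mid\theta,Y').
\]
The $i$-th term vanishes if $\Sigma'_{ii}=0$. Otherwise, the conditional probability that $i\in S$ is $\Phi\big((y_i+Y_i'-\theta)/\sqrt{\Sigma'_{ii}}\big)$, where $\Phi$ is the standard normal distribution function. The binary entropy of $\Phi(t)$ is integrable over $t\in\R$, and $\theta$ has density at most one. So the $i$-th term is $O(\sqrt{\Sigma'_{ii}})$. Finally, $\sum_i\sqrt{\Sigma'_{ii}}\le\sqrt{d\tr\Sigma'}$.
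\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main} for intermediate horizons]
We use a one-point gradient estimate in the manner of~\cite{FKM}. Let $\sigma=(n^2/T)^{1/3}\le1$. Let $Y$ have independent coordinates with density $\cos^2(\pi y/2)$ on $[-1,1]$. The score $\psi(y)=\pi\tan(\pi y/2)$ has mean zero and second moment $\pi^2$. By~\eqref{eq:layer}, the function
\[
 F_t(x)=\E\int_{-\sigma}^{1+\sigma}f_t(\{x+\sigma Y>\theta\})\,d\theta
\]
is convex on $[0,1]^n$. It also satisfies $F_t(\one_A)\le f_t(A)+4\sigma$.

At the current point $x_t$, draw $Y$ and a uniform $\theta\in[-\sigma,1+\sigma]$, and play $S_t=\{x_t+\sigma Y>\theta\}$. The conditional expected loss is at most $F_t(x_t)$. The vector with coordinates
\[
 \frac{1+2\sigma}\sigma\,f_t(S_t)\,\psi(Y_i)\,\one_{\{|x_{t,i}-\theta|\le\sigma\}}
\]
is an unbiased estimate of $\nabla F_t(x_t)$. The indicator does not change the mean, because $S_t$ does not depend on $Y_i$ when the indicator vanishes. The expected squared norm of this vector is $O(n/\sigma)$.

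Projected online gradient descent on $[0,1]^n$ with step size $\eta$ has linear regret at most $n/(2\eta)$ plus $\eta/2$ times the sum of the squared gradient norms~\cite{Zin}. With $\eta=\sqrt{\sigma/T}$, the regret against any fixed $A$ is therefore $O(n\sqrt{T/\sigma}+\sigma T)=O((nT)^{2/3})$.
\end{proof}

\end{document}
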